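# Lower bounds for matrix factorizations: the Ulrich complexity conjecture and superpolynomial growth in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Buchweitz–Greuel–Schreyer rank conjecture for graded Ulrich modules, in every degree and characteristic. This is the conjecture of Bläser, Eisenbud and Schreyer on Ulrich complexity. We also show that every reduced matrix factorization of a hypersurface with singular locus of codimension $c$ has size at least $\exp(\sqrt c)/(4\sqrt c)$. For forms of fixed degree the size grows exponentially in $c$. The same method gives superpolynomial lower bounds for free complexes with finite length homology and for Halperin's toral rank conjecture.

## 1. Introduction

Let $(S,\mathfrak m)$ be a regular local ring and $0\ne f\in\mathfrak m^2$. A *matrix factorization* of size $N\ge1$ is a pair of $N\times N$ matrices with $\varphi\psi=\psi\varphi=fI$. It is *reduced* if all entries lie in $\mathfrak m$. Put
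$$c(f)=\dim S-\dim\operatorname{Sing}(S/f).$$
For a form $f$, this is the codimension of the singular locus in affine space.

Tensor products produce factorizations of $f_1+\dots+f_s$ whose size is exponential in $s$. Sheng and Tribone [ST] use them to construct indecomposable Ulrich modules of rank $d^{s-2}$ for $\sum_{i=1}^s x_{i1}\cdots x_{id}$, and raise the question of more efficient constructions. The central conjecture in the subject says that exponential growth is unavoidable.

**Conjecture** (Buchweitz–Greuel–Schreyer [BGS]). Every nonfree maximal Cohen–Macaulay module over $S/f$ has rank at least $2^{\lceil c(f)/2\rceil-2}$.

The *Ulrich complexity* $\operatorname{uc}(f)$ of a form is the least $r\geq 1$ for which there is a factorization $(\varphi,\psi)$ with $\varphi$ linear and $\det\varphi=f^r$. Bläser, Eisenbud and Schreyer [BES] conjectured that it satisfies the same bound. They introduced it in the hope that its growth for the permanent would be more accessible than Valiant's conjecture.

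### Previous results

The first conjecture is known for quadrics [Kn, BEH], in some cases of small rank, and for forms that are sufficiently generic among those of given degree and strength. See Erman [Er] for the last result and for references. To my knowledge, no superlinear bound in $c(f)$ was known for the size of an arbitrary reduced factorization.

For Ulrich bundles of rank $r$ on a smooth complex hypersurface of dimension $m$ and degree $d$, the following were known.

* $r\ge\sqrt{m+2}-1$, by [BES].
* $r\ge m-2$ for $m\ge43$, by Lopez, Raychaudhury and Takahashi [LRT].
* $r$ is divisible by $\prod_{p\mid d}p^{\lfloor k/(p-1)\rfloor}$, where $k=\lfloor (m-1)/2\rfloor$, by Dhillon, Ramanathan and Visscher [DRV].

The last result settles even $d$ in characteristic zero. It gives nothing when $d$ has only large prime factors.

### New results

**Theorem A.** *Let $f$ be a nonzero form of degree $d\ge2$ over an algebraically closed field. Then*
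$$\operatorname{uc}(f)\ge 2^{\lceil c(f)/2\rceil-2}.$$
*In particular, every Ulrich bundle on a smooth hypersurface of dimension $m$ and degree $d\ge2$ has rank at least $2^{\lfloor (m-1)/2\rfloor}$.*

Quadrics attain this bound. For the polynomials of [ST] we have $c=2s$, so $2^{s-2}\le\operatorname{uc}\le d^{s-2}$.

Xie [Xi] proved that the complex $n\times n$ permanent has $c=2n$. Hence
$$\operatorname{uc}(\operatorname{per}_n)\ge2^{n-2}\qquad\text{for every }n\ge2 .$$
For even $n$ this also follows by combining [DRV] and [Xi]. Section 3.3 proves exponential growth without using [Xi].

**Theorem B.** *Let $S$ be a regular local ring containing a field, let $0\ne f\in\mathfrak m^2$, and put $c=c(f)$. Every reduced matrix factorization of $f$ has size*
$$N\ge\frac{\exp(\sqrt c)}{4\sqrt c}.$$

**Theorem C.** *Let $f$ be a form of degree $d\ge2$ over an algebraically closed field, with $c=c(f)\ge3$. Every reduced matrix factorization of $f$ over the power series ring has size*
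$$N\ge\frac{1}{\sqrt{2d}\,c^{1/4}}\exp\Big(\frac{c-1}{4d}\Big).$$

The cokernel of $\varphi$ has rank at least $N/d$. So on smooth hypersurfaces of any fixed degree, the ranks of all nonsplit arithmetically Cohen–Macaulay bundles grow exponentially with the dimension. Theorems B and C also apply to the reduced factorizations with more than two factors studied in [ST], by multiplying all factors but one.

**Theorem D.** *Let $n\ge1$.*

1. *Over an $n$-dimensional Noetherian local ring containing a field, a bounded complex of finite free modules with nonzero finite length homology has total rank at least $\exp(\sqrt n)/(2\sqrt n)$.*
2. *If $X$ is a nonempty finite $(S^1)^n$-CW complex with finite stabilizers, then*
$$\dim H^*(X;\mathbb Q)\ge\frac{\exp(2\sqrt n)}{4n}.$$

In (1), over regular rings, the bound $2^n$ holds for resolutions of modules [Wa] and for all such complexes in characteristic two [Va]. It fails for complexes in other characteristics [IW]. In (2), Halperin's toral rank conjecture predicts $2^n$. In characteristic zero, the general bounds known to me for both problems are linear in $n$; see [AP, Am].

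We do not prove Halperin's conjecture, nor the Buchweitz–Greuel–Schreyer conjecture beyond the graded Ulrich case.

### Method

An endomorphism bundle or complex contains the identity. After tensoring with a vector bundle $W$, the identity produces $h^0(W)$ cohomology classes. We choose $W$ so that each unit of rank can account for very few of them.

The bundles $W$ are the supernatural bundles of Eisenbud and Schreyer [ES]. Pairing them with free complexes is the basic operation of Boij–Söderberg theory [ES, EE], which Zoller [Zo] has applied to toral rank. Our use of Frobenius is in the spirit of [IMW]. Step 3 of Section 5 is modelled on the orthogonality of approximate Zariski decompositions [BDPP].

## 2. The test bundles

Let $K$ be algebraically closed and $m\ge1$. Write $h^*=\sum_i h^i$.

Multiplication of binary linear forms gives a finite flat map $\mu:(\mathbb P^1)^m\to\mathbb P^m$ of degree $m!$, with $\mu^*\mathcal O(1)=\mathcal O(1,\dots,1)$. For $b\in\mathbb Z^m$ put, as in [ES],
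$$W_b=\mu_*\mathcal O(b_1-1,\dots,b_m-1).$$
By the Künneth formula,
$$\chi(W_b(x))=\prod_j(x+b_j),\qquad h^*(W_b(x))=\prod_j|x+b_j|. \tag{2.1}$$
The cohomology of $W_b(x)$ is concentrated in degree $\#\{j:x+b_j<0\}$.

**Lemma 2.1.** *For a fixed coherent sheaf $\mathcal F$ on $\mathbb P^m$ of generic rank $r$, and $|b|=1+\max|b_j|$,*
$$h^*(\mathcal F\otimes W_b)\le r\prod_j|b_j|+O(|b|^{m-1}).$$

*Proof.* Choose an injection $\mathcal O(-a)^r\to\mathcal F$ with torsion cokernel. By (2.1), it suffices to show that $h^*(\mathcal G(b))=O(|b|^t)$ for every coherent sheaf $\mathcal G$ of dimension at most $t$ on $(\mathbb P^1)^m$.

This is clear for $t=0$. In general, choose a fibre $D_j$ of the $j$-th projection containing no associated point of $\mathcal G$. Changing $b_j$ by one changes $h^*(\mathcal G(b))$ by at most the total cohomology of a twist of $\mathcal G|_{D_j}$. That is $O(|b|^{t-1})$ by induction. ∎

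## 3. Ulrich complexity

### 3.1. The main inequality

We prove Theorem A. We may assume $k=\lceil c(f)/2\rceil-2\ge0$. Put $m=2k+1$.

Since $m+2\le c(f)$, a general $\mathbb P^{m+1}$ misses the singular locus. By Bertini's theorem it cuts out a smooth hypersurface $X$. Restrict a factorization with $\varphi$ linear of size $N=rd$ to this subspace. Then
$$E=\operatorname{coker}\big(\varphi:\mathcal O(-1)^N\to\mathcal O^N\big)$$
is a vector bundle of rank $r$ on $X$. We must show $r\ge2^k$.

Define
$$(a_0,a_1,a_2,\dots)=(0,1,d,d+1,2d,2d+1,\dots),\qquad P_j(x)=\prod_{i<j}(x+a_i).$$

**Proposition 3.1.** *With $P=P_m$,*
$$r^2\ge\frac{(m+1)!\,d^{m-1}}{P(d)P(d-1)}\sum_{i=1}^{d-1}P(i).$$

*Proof.* On $X$, the matrices $\varphi,\psi$ give a resolution of $E$ with terms $\mathcal O_X(-a_j)^N$ and second syzygy $E(-d)$. Dualizing the periodic complex shows that $E'=E^\vee(d-1)$ is the cokernel of the transpose of $\varphi$.

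Let $\pi:X\to\mathbb P^m$ be projection from a point outside $X$. The matrix $\varphi$ is invertible at that point, so $\pi_*E'=\mathcal O^N$. Set
$$G=\pi_*(E\otimes E').$$
Then $G$ has a resolution with terms $\mathcal O(-a_j)^{N^2}$ and second syzygy $G(-d)$.

*A lower bound for an Euler characteristic.* Take $W=W_{(a_0,\dots,a_{m-1})}$. By (2.1), the first $m$ terms of the resolution of $G$ have no cohomology after tensoring with $W$. Thus $H^i(G\otimes W)$ is the $(i+m)$-th cohomology of a coherent sheaf on $\mathbb P^m$, and it vanishes for $i>0$.

The identity of $E$ gives an injection
$$\bigoplus_{i=0}^{d-1}\mathcal O(i)=\pi_*\mathcal O_X(d-1)\hookrightarrow G.$$
Therefore
$$\chi(G\otimes W)=h^0(G\otimes W)\ge\sum_{i=1}^{d-1}P(i). \tag{3.1}$$

*The class of $G$.* Work in $K_0(\mathbb P^m)_{\mathbb Q}=\mathbb Q[t]/(1-t)^{m+1}$, where $t=[\mathcal O(-1)]$. The element $\sigma(t)=1+t+\dots+t^{d-1}$ is a unit. The resolution gives $(1-t^d)[G]=N^2(1-t)$, so
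$$[G]-N^2/\sigma(t)\in\mathbb Q\cdot(1-t)^m.$$
The relative dualizing sheaf of $\pi$ is $\mathcal O_X(d-1)$. Duality therefore gives $G\cong G^\vee(d-1)$.

The involution $g(t)\mapsto t^{1-d}g(t^{-1})$ thus fixes both $[G]$ and $1/\sigma(t)$. It negates $(1-t)^m$, because $m$ is odd. Hence $[G]=N^2/\sigma(t)$.

*Evaluation.* Let $\tau$ be the shift operator $\tau p(x)=p(x-1)$ on $\mathbb Q[x]$. Define $\lambda(p)=(\sigma(\tau)^{-1}p)(0)$. Then
$$\chi(G\otimes W)=N^2\lambda(P),\qquad\lambda(1)=1/d,\qquad \lambda\big(p(x)-p(x-d)\big)=p(0)-p(-1).$$
We have $P_{j+2}(x-d)=(x-d)(x-d+1)P_j(x)$ and $a_j+a_{j+1}=jd+1$. It follows that
$$P_{j+2}(x)-P_{j+2}(x-d)=(j+2)d\,P_{j+1}(x)-(a_j+d)(a_j+d-1)P_j(x).$$
The functional $\lambda$ kills the left side, since $P_{j+2}(0)=P_{j+2}(-1)=0$. By induction,
$$\lambda(P)=\frac{P(d)P(d-1)}{d^{m+1}(m+1)!}.$$
Substituting this and $N=rd$ into (3.1) proves the proposition. ∎

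### 3.2. The numerical estimate

Put $\epsilon=1/d$. We have
$$P_m(d)=d^m(k+1)!\prod_{j=1}^k(j+\epsilon),\qquad (m+1)!=2\cdot4^k(k+1)!\prod_{j=1}^k(j+\tfrac12).$$
So Proposition 3.1 says $r^2\ge4^k\rho_k$, where
$$\rho_k=\frac2d\prod_{j=1}^k\frac{j+\frac12}{j+\epsilon}\ \sum_{i=1}^{d-1}\frac{P_{2k+1}(i)}{P_{2k+1}(d-1)} .$$
Since $r$ is an integer, the next lemma completes the proof of Theorem A.

**Lemma 3.2.** *For all $d\ge2$ and $k\ge0$, we have $\rho_k>(1-2^{-k})^2$.*

*Proof.* If $d=2$ or $k=0$, then $\rho_k=1$. Also $\rho_1=(7d-2)/(8d-4)>1/4$. So assume $d\ge3$ and $k\ge2$.

Put $s=d-2$ and $\theta=2s/(2s+3)\in(0,1)$. Define
$$F=173s^3+1007s^2+1920s+1200,\qquad F_1=241s^3+1277s^2+2182s+1200 .$$
The power sum formulas, applied to $P_5(i)=i(i+1)(i+d)(i+d+1)(i+2d)$, give
$$\sum_{i=1}^{d-1}P_5(i)=\frac{d^3-d}{60}F,\qquad \sum_{i=1}^{d-1}(d-1-i)P_5(i)=\frac{d^3-d}{420}\,sF_1 .$$
Let $\mathbb E$ denote the average over $1\le i\le d-1$ with weights $P_5(i)$. Put $u=(d-1-i)/d$. Then
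$$\frac1{\rho_2}=1+\frac{s(19s^2+81s+80)}{F}\le1+\frac\theta9,\qquad \mathbb Eu=\frac{sF_1}{7dF}\le u_0:=\frac{d-2}{5d+2}. \tag{3.2}$$
These two inequalities amount to
$$9(2s+3)(19s^2+81s+80)\le2F,\qquad (5s+12)F_1\le7(s+2)F,$$
and both hold coefficient by coefficient in $s$.

From the definition of $\rho_k$,
$$\rho_k=\rho_2\,\mathbb E\prod_{j=3}^kg_j(u),\qquad g_j(u)=\frac{j+\frac12}{j+\epsilon}\Big(1-\frac uj\Big)\Big(1-\frac u{j+1-\epsilon}\Big).$$
The product is convex and nonincreasing on $[0,1]$. Jensen's inequality gives $\rho_k\ge\rho_2\prod_{j=3}^k g_j(u_0)$.

Write $\eta=\frac12-\epsilon$, so that $u_0=2\eta/(5+2\epsilon)$ and $\theta=4\eta/(2-\epsilon)$. For $j\ge3$,
$$\begin{aligned}
(j+\epsilon)(g_j(u_0)-1)&\ge\eta-u_0\Big(2+\frac1{2j}-\frac\eta{j+1}\Big)\\
&\ge\eta-u_0\Big(\frac{13}6-\frac\eta4\Big)
=\eta\,\frac{11+18\epsilon}{60+24\epsilon}
\ge\Big(1+\frac\epsilon3\Big)\frac\theta{11}.
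\end{aligned}$$
The last step is equivalent to $2+99\epsilon-230\epsilon^2\ge0$, which holds for $0<\epsilon\le1/3$. Hence $g_j(u_0)\ge1+\theta/(11j)$.

With $\ell_k=\sum_{j=3}^k1/j$, we obtain from (3.2)
$$\rho_k\ge\frac{1+\theta\ell_k/11}{1+\theta/9}\ge\min\Big\{1,\ \frac9{10}\Big(1+\frac{\ell_k}{11}\Big)\Big\}.$$
For $k\ge9$ we have $\ell_k>11/9$, so $\rho_k>1$. The remaining cases are:

| $k$ | $2,3,4$ | $5$ | $6$ | $7$ | $8$ |
|---|---|---|---|---|---|
| $\rho_k\ge$ | $0.900$ | $0.964$ | $0.977$ | $0.989$ | $0.999$ |
| $(1-2^{-k})^2<$ | $0.879$ | $0.939$ | $0.970$ | $0.985$ | $0.993$ |

∎

The proof also shows that in dimension $m\ge19$, quadrics are the only smooth hypersurfaces of degree at least two attaining the bound of Theorem A.

### 3.3. The permanent

Here is a direct proof that $c(\operatorname{per}_n)\ge n$ over $\mathbb C$. With Theorem A, it already gives exponential growth of $\operatorname{uc}(\operatorname{per}_n)$.

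Consider the linear map $(x,y)\mapsto(x_i+y_j)_{i,j}$ from $\mathbb C^{2n}$ to matrices. The subpermanent omitting row $i$ and column $j$ is
$$\sum_{t=0}^{n-1}t!\,(n-1-t)!\ e_t(x_l:l\ne i)\ e_{n-1-t}(y_l:l\ne j),$$
where $e_t$ is the elementary symmetric polynomial. This is a nondegenerate pairing of $\prod_{l\ne i}(z+x_l)$ with $\prod_{l\ne j}(z+y_l)$, on the $n$-dimensional space of polynomials of degree less than $n$.

Suppose the $x_i$ take $a$ distinct values and the $y_j$ take $b$ distinct values. By partial fractions, the two families of polynomials span spaces of dimensions $a$ and $b$. If all subpermanents vanish, then $a+b\le n$.

So the preimage of the singular locus has dimension at most $n$. The singular locus is a cone of codimension $c$, so its preimage has dimension at least $2n-c$. Thus $c\ge n$.

## 4. Unital complexes

A *unital complex* over a local ring $(S,\mathfrak m)$ is a nonzero $\mathbb Z/2$-graded complex $(A,\partial)$ of finite free modules with the following structure:

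* a graded bilinear product satisfying the Leibniz rule;
* a cycle $1\in A^0$ with $1\cdot a=a$ for all $a\in A$.

Associativity is not required. We call $A$ *minimal* if $\partial A\subseteq\mathfrak mA$. We also regard $A$ as a $2$-periodic complex.

Nakayama's lemma gives $1\notin\mathfrak mA$. If $u\in S$ and $u1=\partial h$, then
$$\partial(ha)+h\,\partial a=ua, \tag{4.1}$$
so multiplication by $u$ is null-homotopic. In particular, if $H(A)$ has finite length, then $A$ is contractible on the punctured spectrum. If also $\dim S\ge1$, then $A^0$ and $A^1$ have the same rank, which we denote by $\beta$.

Let $T_n$ be the Chebyshev polynomial of the first kind.

**Theorem 4.1.** *Let $S$ be a Noetherian local ring of dimension $n\ge1$ containing a field. Every minimal unital complex with finite length homology satisfies*
$$\beta\ge\frac{T_n(1+2/n)-1}{2n}\ge\frac{\exp(2\sqrt n)}{8n}.$$

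The middle term equals $\sinh^2(v)/n$, where $v=n\operatorname{arsinh}(n^{-1/2})$. For $n=1$ the second inequality is immediate. For $n\ge2$ it follows from $v\ge\sqrt n-1/(6\sqrt n)$, which gives $\sinh v\ge0.4\exp(\sqrt n)$. The first inequality is proved in Section 5. We first deduce Theorems B and D.

*Proof of Theorem B.* Let $\Delta=\begin{pmatrix}0&\varphi\\ \psi&0\end{pmatrix}$. Let $A$ be the graded algebra $\operatorname{End}(S^N\oplus S^N)$, with differential the graded commutator with $\Delta$. This is a minimal unital complex with $\beta=2N^2$.

Let $I$ be the annihilator of the class of $1$. Away from $\operatorname{Sing}(S/f)$, the factorization is locally a sum of copies of $(1,f)$ and $(f,1)$, hence contractible. So $\dim S/I\le\dim S-c$.

Factor out $\dim S-c$ elements of $\mathfrak m$ that together with $I$ generate an $\mathfrak m$-primary ideal. The quotient has dimension at least $c$. Factor out further parameters until the dimension is exactly $c$. By (4.1), the homology over this quotient has finite length. Theorem 4.1 gives $2N^2\ge\exp(2\sqrt c)/(8c)$. ∎

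*Proof of Theorem D.* (1) We may assume the complex is minimal. It is contractible on the punctured spectrum, so its even and odd parts have the same rank $N$. Apply Theorem 4.1 to its endomorphism complex, for which $\beta=2N^2$.

(2) We may assume $X$ connected. Let $R=\mathbb Q[t_1,\dots,t_n]$. The Sullivan model $C$ of the Borel fibration is a differential graded $R$-algebra. As a differential graded $R$-module, it is homotopy equivalent to the minimal Hirsch–Brown model $A=R\otimes H^*(X;\mathbb Q)$, whose differential has entries in $(t_1,\dots,t_n)$; see [AP]. Their homology is the equivariant cohomology of $X$. It is finite-dimensional because the stabilizers are finite.

Localize at the origin, and let $i:A\to C$ and $p:C\to A$ be inverse homotopy equivalences. Put $a*b=p(i(a)i(b))$ and $1_A=p(1)$. The chain map $\vartheta(a)=1_A*a$ is homotopic to the identity, so it is invertible by minimality. The product $ab=\vartheta^{-1}(a*b)$ makes $A$ a minimal unital complex. Theorem 4.1 applies, and $\dim H^*(X;\mathbb Q)=2\beta$. ∎

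## 5. Proof of Theorem 4.1

We use two known theorems.

* **Hochster's finiteness theorem** [BH, Theorem 8.4.1]. Suppose a finite system of polynomial equations over $\mathbb Z$ has a solution $(x_1,\dots,x_n,y)$ in a Noetherian local ring containing a field, with $x$ a system of parameters. Then it has such a solution in the localization, at a maximal ideal, of a finitely generated domain over a finite field.
* **Volume equals multiplicity** [Cu]. Let $\mathfrak a_l$, $l\ge1$, be $\mathfrak m$-primary ideals with $\mathfrak a_l\mathfrak a_{l'}\subseteq\mathfrak a_{l+l'}$ in an analytically unramified local ring $S$ of dimension $n$. Then the limits of $n!\,\ell(S/\mathfrak a_l)/l^n$ and $e(\mathfrak a_l)/l^n$ exist and are equal.

Here $\ell$ denotes length and $e$ denotes Hilbert–Samuel multiplicity. The case $n=1$ of the theorem says only $\beta\ge1$, so assume $m=n-1\ge1$.

### Step 1. Reduction to positive characteristic

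There is a system of parameters $x$ with $x_i1=\partial h_i$. Every entry of $\partial$ has a power in $(x)$. These conditions and the axioms of a unital complex form a finite system of polynomial equations over $\mathbb Z$.

Apply Hochster's theorem. Then extend the ground field, pass to an irreducible component, normalize and localize. We may thus assume that $S$ is the local ring of a closed point on a normal $n$-dimensional variety over $K=\overline{\mathbb F}_p$.

For a power $q$ of $p$, let $A_q$ be the base change of $A$ along the $q$-th power map. It is again a minimal unital complex with finite length homology, and it has the same $\beta$.

### Step 2. The divisor that kills the unit

Let $\rho\ge1$ be the generic rank of $\partial:A^1\to A^0$. Let $I_t$ be its ideal of $t\times t$ minors, with $I_0=S$. The ideals $I_1,\dots,I_\rho$ are $\mathfrak m$-primary, since $A$ is minimal and is contractible on the punctured spectrum. Let $Y_0$ be the normalized blow-up of their product.

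Over each local ring of $Y_0$, the matrix of $\partial$ is equivalent to
$$\operatorname{diag}(c_1,\dots,c_\rho,0,\dots,0),\qquad c_1\mid c_2\mid\dots\mid c_\rho\ne0 .$$
Indeed, some entry generates the principal ideal $I_1$. Clear its row and column. The remaining block again has principal ideals of minors, so we can repeat.

In this local ring, the annihilator of the class of $1$ is exactly $(c_\rho)$. It contains $c_\rho$ because $1$ is torsion in the cokernel. Conversely, the $\rho$-th basis vector of $A^0$ is a cycle whose class has annihilator $(c_\rho)$. By (4.1), anything that kills $1$ kills this class.

The elements $c_\rho$ define an effective Cartier divisor $B$, with $\mathcal O(-B)=I_\rho I_{\rho-1}^{-1}\mathcal O_{Y_0}$. The diagonal form is preserved by base change. So on $Y_0$, and on every further blow-up, we have:

$$\text{the annihilator of }1\text{ in the homology sheaf of }A_q\text{ is }\mathcal O(-qB). \tag{5.1}$$

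### Step 3. A polarization close to that divisor

Put $\mathfrak a_l=H^0(Y_0,\mathcal O(-lB))\subseteq S$. Then $I_\rho^l\subseteq\mathfrak a_l\subseteq\overline{\mathfrak m^l}$, where the bar denotes integral closure. Hence
$$V=\lim\frac{n!\,\ell(S/\mathfrak a_l)}{l^n}=\lim\frac{e(\mathfrak a_l)}{l^n}\ge e(\mathfrak m)>0 .$$

Fix $\varepsilon>0$. Replacing $A$ by $A_{q_0}$ replaces $\mathfrak a_l$ by $\mathfrak a_{q_0l}$ and $V$ by $q_0^nV$. Taking $q_0$ large, we may assume that $\mathfrak a=\mathfrak a_1$ satisfies
$$e(\mathfrak a)\le(1+\varepsilon)V. \tag{5.2}$$

Let $Y$ be the normalized blow-up of $\mathfrak a\mathcal O_{Y_0}$, and write $\mathfrak a\mathcal O_Y=\mathcal O(-H)$. Then $H\ge B$. The divisor $H$ is a projective $K$-scheme of dimension $m$, and its support is the closed fibre.

Choose generators $g_1,\dots,g_n$ of a reduction of $\mathfrak a$. They generate $\mathcal O(-H)$, so they define a morphism
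$$\gamma:Y\to\mathbb P^m_K,\qquad\gamma^*\mathcal O(1)=\mathcal O(-H).$$
The degree of $\mathcal O(-H)$ on $H$ is $e(\mathfrak a)$ [Fu, §§4.2–4.3]. Since $\dim H=m$, the higher direct images of $\mathcal O_H$ are torsion sheaves, and $\gamma_*\mathcal O_H$ has generic rank $e(\mathfrak a)$.

Put $\mathfrak b_l=H^0(Y,\mathcal O(-lH))$. Then $\mathfrak a^l\subseteq\mathfrak b_l\subseteq\mathfrak a_l=H^0(Y,\mathcal O(-lB))$. By (5.2),
$$\ell(\mathfrak a_l/\mathfrak b_l)\le\varepsilon Vl^n/n!+o(l^n). \tag{5.3}$$

### Step 4. Three length estimates

Let $w(x)=\prod_{j=1}^m(x+z_j)$ be the monic multiple of $\frac{d}{dx}T_n(1+2x/n)$. All $z_j$ lie in $(0,n)$. Since $T_n$ has total variation $2n$ on $[-1,1]$,
$$\frac{\int_0^1w}{\int_{-n}^0|w|}=\frac{T_n(1+2/n)-1}{2n}. \tag{5.4}$$

For a large power $q$ of $p$, put $b_j=\lceil qz_j\rceil$, $W=W_b$ and $\mathcal W=\gamma^*W$. Consider the $S$-modules
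$$M_H=H^0(\mathcal W(-qH))\ \subseteq\ M_B=H^0(\mathcal W(-qB))\ \subseteq\ M=H^0(\mathcal W).$$
Below, $Y$ is fixed and $q\to\infty$.

**Claim 1.** $\ \ell(M/M_H)\ge Vq^n\int_0^1w-o(q^n)$.

The graded module $\bigoplus_{i\ge0}\mathfrak b_i/\mathfrak b_{i+1}$ embeds in $\bigoplus_{i\ge0}H^0(\gamma_*\mathcal O_H(i))$. So it is finitely generated over the coordinate ring of $\mathbb P^m$. Its rank $\nu$ is the limit of $n!\,\ell(S/\mathfrak b_l)/l^n$, and therefore $\nu\ge V$.

Choose $\nu$ linearly independent elements of a common degree $\kappa$, and lift them to $u_1,\dots,u_\nu\in\mathfrak b_\kappa$. They define an injection $\mathcal O(-\kappa)^\nu\to\gamma_*\mathcal O_H$.

For $s_1,\dots,s_\nu\in H^0(W(i-\kappa))$, the section $\sum u_j\gamma^*s_j$ of $\mathcal W(-iH)$ therefore restricts to zero on $H$ only if all $s_j$ are zero. Hence
$$\ell(M/M_H)\ge\nu\sum_{i=\kappa}^{q-1}h^0(W(i-\kappa)).$$
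The claim follows from (2.1) by Riemann sums.

**Claim 2.** $\ \ell(M_B/M_H)\le C_n\varepsilon Vq^n+o(q^n)$, *where $C_n$ depends only on $n$.*

All $b_j$ are at most $nq$. Serre duality and Section 2 then show that $W^\vee(nq)$ is $0$-regular, hence globally generated. It has rank $m!$, so $m!+m$ general sections generate it. Dualizing gives a locally split injection
$$W\hookrightarrow\mathcal O(nq)^{m!+m}.$$
Pull this back to $Y$. Because it is locally split, it induces an injection of $M_B/M_H$ into $m!+m$ copies of
$$H^0(\mathcal O(-nqH-qB))/\mathfrak b_{(n+1)q}\ \subseteq\ \mathfrak a_{(n+1)q}/\mathfrak b_{(n+1)q}.$$
Now apply (5.3).

**Claim 3.** $\ \ell(M/M_B)\le\beta\,e(\mathfrak a)\,q^n\int_{-n}^0|w|+o(q^n)$.

The scheme $Y$ is projective over $S$, and its closed fibre has dimension $n-1$. Choose $n$ hypersurface sections with no common point on that fibre, and hence none on $Y$. Their complements form an affine cover $U_1,\dots,U_n$. We compute hypercohomology $\mathbb H$ with the bounded Čech complex of this cover.

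Consider
$$\alpha:M\to\mathbb H^0(Y,A_q\otimes\mathcal W),\qquad s\mapsto1\otimes s.$$
If $\alpha(s)=0$, then $1\otimes s$ is locally a boundary, so $s\in M_B$ by (5.1). Hence $\ell(M/M_B)\le\ell(\operatorname{im}\alpha)$.

Next we show that $\operatorname{im}\alpha$ maps to zero in $\mathbb H^0(A_q\otimes\mathcal W(nqH))$. By (5.1) and $H\ge B$, there are sections $h_i$ of $A^1_q\otimes\mathcal O(qH)$ over the affine sets $U_i$ with $\partial h_i=1$. For $i_0<\dots<i_t$ put
$$h_{i_0\dots i_t}=h_{i_0}(h_{i_1}(\cdots(h_{i_t}1))),\qquad h_\emptyset=1 .$$
There are at most $n$ factors $h_i$, so these are sections of $A_q\otimes\mathcal O(nqH)$ over $U_{i_0}\cap\dots\cap U_{i_t}$. The Leibniz rule gives
$$\partial h_{i_0\dots i_t}=\sum_j(-1)^jh_{i_0\dots\widehat{i_j}\dots i_t}.$$
The right side is the Čech coboundary of the preceding cochain. So the sum of these cochains over $0\le t\le n-1$, with suitable signs depending on $t$, has total differential $1$. Tensoring it with $s$ shows that $1\otimes s$ becomes a boundary.

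By the long exact sequence,
$$\ell(\operatorname{im}\alpha)\le\ell\,\mathbb H^{-1}\big(A_q\otimes(\mathcal W(nqH)/\mathcal W)\big).$$
Filter $\mathcal W(nqH)/\mathcal W$ with quotients $\mathcal W(iH)|_H$, for $1\le i\le nq$. Every term of $A_q$ is free of rank $\beta$, so the hypercohomology spectral sequence gives
$$\ell(\operatorname{im}\alpha)\le\beta\sum_{i=1}^{nq}h^*\big(H,\gamma^*W(-i)\big).$$
By the Leray spectral sequence and Lemma 2.1,
$$h^*\big(H,\gamma^*W(-i)\big)\le e(\mathfrak a)\prod_j|b_j-i|+O(q^{m-1}),$$
uniformly for $1\le i\le nq$. Summing over $i$ proves Claim 3.

### Step 5. Conclusion

We have $\ell(M/M_H)=\ell(M_B/M_H)+\ell(M/M_B)$. Divide by $Vq^n$ and let $q\to\infty$. The three claims and (5.2) give
$$\int_0^1w\le C_n\varepsilon+(1+\varepsilon)\beta\int_{-n}^0|w|.$$
Here $w$, $C_n$ and $\beta$ do not depend on $\varepsilon$. Let $\varepsilon\to0$ and use (5.4). ∎

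## 6. Exponential growth in fixed degree

**Proposition 6.1.** *Let $A$ be a minimal unital complex over $K[[x_1,\dots,x_n]]$, with $K$ algebraically closed and $n\ge2$. Suppose the class of $1$ is killed by a homogeneous system of parameters $g_1,\dots,g_n$ whose degrees sum to $D$. Then*
$$\beta\ge\frac{\sqrt{2n-1}}{D}\exp\Big(\frac{n(n-1)}{2D}\Big).$$

*Proof.* Put $m=n-1$. We first show that every vector bundle $W$ on $\mathbb P^m$ satisfies
$$h^0(W)\le\beta\sum_{i=1}^Dh^*(W(-i)). \tag{6.1}$$

Write $g_i1=\partial h_i$. The iterated products of the $h_i$, as in Claim 3, define a chain map $L\to A$ sending $1$ to $1$, where $L$ is the Koszul complex of $g$ over $K[x]$.

Let $C=\bigoplus_jC_j$, where $C_j$ is the Čech complex of $W(j)$ for the standard cover. This is a bounded complex of graded $K[x]$-modules. Put $Q=C_{\ge-D}/C_{>0}$. It is killed by $\mathfrak m^{D+1}$, so it is a complex of modules over the power series ring. Its degree zero part $Q_0$ is a subcomplex killed by $\mathfrak m$.

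The generators of $L$ have degrees between $0$ and $D$. So the part of $Q\otimes L$ of internal degree zero is the Čech complex of $W\otimes\widetilde L$. This is acyclic, because $\widetilde L$ is an exact complex of bundles. Thus for every $s\in H^0(W)$, the cycle $s\otimes1$ is a boundary in $Q\otimes L$, and hence in $Q\otimes A$.

On the other hand, $Q_0\otimes A=Q_0\otimes_K(A/\mathfrak mA)$. The differential on $A/\mathfrak mA$ is zero, and $1\ne0$ there. So $s\mapsto s\otimes1$ embeds $H^0(W)$ in $H^0(Q_0\otimes A)$. The long exact sequence gives
$$h^0(W)\le\dim H^{-1}((Q/Q_0)\otimes A).$$
Filtering $Q/Q_0$ by internal degree proves (6.1).

It remains to choose $W$. For real polynomials of degree at most $m$, put $\|w\|=\sum_{i=1}^D|w(-i)|$. This is a norm, since $D>m$. Minimize it subject to $w(0)=1$, and choose a minimizer with as many zeros in $\{-1,\dots,-D\}$ as possible.

This minimizer has $m$ such zeros. Otherwise some nonzero $v$ of degree at most $m$ vanishes at all of them and at $0$. Then $\|w+tv\|$ is affine in $t$ near $0$, hence constant by minimality. It stays constant until a new zero appears, a contradiction.

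So $w=\prod_j(1+x/b_j)$ with positive integers $b_j$. Applying (6.1) and (2.1) to $W_b$ gives $\beta\ge1/\|w\|$.

To bound the minimum, use the discrete Chebyshev polynomial
$$t_m(x)=m!\,\delta^m\left[\binom xm\binom{x-D}m\right],$$
where $\delta$ is the forward difference. By [Sz, §2.8] and direct evaluation at $-1$,
$$\sum_{x=0}^{D-1}t_m(x)^2=\frac D{2m+1}\prod_{i=1}^m(D^2-i^2),\qquad|t_m(-1)|=\prod_{i=1}^m(D+i).$$
Compare $w$ with $t_m(-1-x)/t_m(-1)$. The Cauchy–Schwarz inequality gives
$$\|w\|^2\le\frac{D^2}{2m+1}\prod_{i=1}^m\frac{D-i}{D+i}\le\frac{D^2}{2m+1}\exp\Big(-\frac{m(m+1)}D\Big).$$
This proves the proposition. ∎

*Proof of Theorem C.* Restrict to a general linear subspace of dimension $c$, as in Section 3.1. The factorization stays reduced. The ideal $J$ generated by $f$ and its partial derivatives is now $\mathfrak m$-primary, so it contains a system of parameters of degree $d$.

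The ideal $J$ kills the class of $1$ in the endomorphism complex. For the partial derivatives, differentiate $\Delta^2=fI$. For $f$ itself, note that $fI$ is the boundary of $\begin{pmatrix}0&\varphi\\0&0\end{pmatrix}$.

Proposition 6.1, with $n=c$ and $D=cd$, gives
$$2N^2\ge\frac1{d\sqrt c}\exp\Big(\frac{c-1}{2d}\Big).$$
Taking square roots proves the theorem. ∎
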